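\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}

\title{Sparse Universal Graphs via Vertex-Balanced Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a class of graphs, the universality problem asks for the smallest graph containing all of its $n$-vertex members. We show that for every subgraph-closed class with strongly sublinear separators, including planar graphs and all proper minor-closed classes, some graph with $n(\log n)^{O(1)}$ vertices and edges contains every $n$-vertex member as an induced subgraph. These classes therefore have adjacency labels with $\log_2 n+O(\log\log n)$ bits, improving the error term $O(\sqrt{\log n})$ known for planar graphs. We also prove the conjecture of Alon, Dodson, Jackson, McCarty, Nenadov, and Southern that $O(n^{2-1/d})$ edges suffice for graphs of density at most $d>1$, and we extend it to hypergraphs. Our proofs put caps on partial tuples, as in vertex balancing for random Tur\'an problems, and enforce them with Beck--Fiala rounding.
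\end{abstract}

\section{Introduction}

This paper concerns sparse graphs which contain every member of a given family. A graph $\Gamma$ is \textit{universal} for a family if it contains each member as a subgraph, and \textit{induced-universal} if it contains each member as an induced subgraph. Kannan, Naor, and Rudich \cite{KNR} observed that an induced-universal graph with $2^L$ vertices amounts to an \textit{adjacency labeling scheme} with $L$ bits: a way of giving the vertices of each member distinct $L$-bit labels so that the adjacency of two vertices can be read off from their labels alone.

For $n$-vertex trees, Chung and Graham \cite{CG} showed that the sparsest universal graph has $\Theta(n\log n)$ edges. Planar graphs have proved much harder. Babai, Chung, Erd\H{o}s, Graham, and Spencer \cite{BCEGS} obtained $O(n^{3/2})$ edges in 1982, and this stood for almost forty years. For labels, Gavoille and Labourel \cite{GL} obtained $(2+o(1))\log_2 n$ bits, and Bonamy, Gavoille, and Pilipczuk \cite{BGP} lowered the constant to $4/3$. The correct exponents were then found by Dujmovi\'c, Esperet, Gavoille, Joret, Micek, and Morin \cite{DEGJMM} for labels and by Esperet, Joret, and Morin \cite{EJM} for edges. Gawrychowski and Janczewski \cite{GJ} sharpened the error term for labels.

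\begin{thm}[\cite{EJM,GJ}]\label{thm:known}
The $n$-vertex planar graphs have a universal graph with $n\cdot 2^{O(\sqrt{\log n\log\log n})}$ edges and an induced-universal graph with $n\cdot 2^{O(\sqrt{\log n})}$ vertices.
\end{thm}

These proofs rely on the product structure of planar graphs. An induced-universal graph with $n^{1+o(1)}$ vertices for each proper minor-closed class has also recently been announced \cite{DGJMMW}. The corresponding lower bounds are only $\Omega(n\log n)$ edges and $\Omega(n)$ vertices, which leaves the following question.

\begin{quest}\label{quest}
Can the error factors in Theorem~\ref{thm:known} be replaced by powers of $\log n$? Can this be done for every proper minor-closed class?
\end{quest}

A second line of work assumes only that the graphs are sparse.

\begin{defn}
The \textit{density} of a graph or hypergraph $H$ is the maximum of $e(H[U])/|U|$ over all non-empty $U\sub V(H)$.
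\end{defn}

Alon and Capalbo \cite{AC} proved the tight bound $O(n^{2-2/\Delta})$ for graphs of maximum degree $\Delta$. For $d$-degenerate graphs, Allen, B\"ottcher, and Liebenau \cite{ABL} showed that $n^{2-1/d}$ is the answer up to logarithmic factors. Alon, Dodson, Jackson, McCarty, Nenadov, and Southern proposed a common strengthening.

\begin{conj}[\cite{ADJMNS}]\label{conj:density}
For every rational $d>1$, the $n$-vertex graphs of density at most $d$ have a universal graph with $O(n^{2-1/d})$ edges.
\end{conj}

They showed that this would be best possible, and they proved an upper bound of $O(n^{2-1/(\lceil d\rceil+1)})$. Under the extra assumption of bounded maximum degree, they obtained $n^{2-1/d}2^{O(\sqrt{\log n})}$ in general and $O(n^{2-1/d})$ for integer $d$.

\section{Main Results}

We answer Question~\ref{quest} positively and prove Conjecture~\ref{conj:density}. Both follow from a single balancing theorem, which we state in Section~\ref{sub:general} after giving its applications.

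\subsection{Graphs with Small Separators}

Our first result needs neither product structure nor an excluded minor.

\begin{defn}
A class of graphs $\cG$ is \textit{monotone} if it is closed under taking subgraphs. It has \textit{strongly sublinear separators} if there are constants $K$ and $\beta<1$ such that every $n$-vertex $G\in\cG$ has a set of at most $Kn^\beta$ vertices whose deletion leaves no component with more than $2n/3$ vertices.
\end{defn}

\begin{thm}\label{thm:separators}
If $\cG$ is a monotone class with strongly sublinear separators, then there exists $C>0$ such that for all $n\ge 3$, some graph with at most $n(\log_2 n)^C$ vertices and at most $n(\log_2 n)^C$ edges contains every $n$-vertex member of $\cG$ as an induced subgraph.
\end{thm}

The hypothesis holds for every proper minor-closed class \cite{AST}. It also holds for subgraphs of intersection graphs of balls in a fixed dimension with a bounded number of balls through each point \cite{MTTV}. Some power of $\log n$ is needed in the edge count already for trees. Numbering the vertices of the graph in Theorem~\ref{thm:separators} gives the following.

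\begin{cor}\label{cor:labels}
Every monotone class with strongly sublinear separators, and in particular every proper minor-closed class, has an adjacency labeling scheme with $\log_2 n+O(\log\log n)$ bits.
\end{cor}

This is the error term obtained in \cite{GL} for graphs of bounded treewidth. To our knowledge, Theorem~\ref{thm:separators} and Corollary~\ref{cor:labels} are new even for planar graphs.

\subsection{Tight Bounds for Bounded Density}

Our second result holds for $r$-uniform hypergraphs, or \textit{$r$-graphs}, and it places no restriction on degrees.

\begin{thm}\label{thm:density}
For every integer $r\ge 2$ and rational $d>1/(r-1)$, there is an $r$-graph with $O(n)$ vertices and $O(n^{r-1/d})$ edges which contains every $n$-vertex $r$-graph of density at most $d$.
\end{thm}

The case $r=2$ is Conjecture~\ref{conj:density}. It also removes the logarithmic factors from the bound of \cite{ABL} for $d$-degenerate graphs with $d\ge2$.

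An $r$-graph of maximum degree $\Delta$ has density at most $\Delta/r$. For $r\ge3$ and $\Delta\ge2$, Theorem~\ref{thm:density} therefore gives $O(n^{r-r/\Delta})$ edges for this family, which matches the counting lower bound. This was known when $r$ is even, $r$ divides $\Delta$, or $\Delta=2$ \cite{HPP}, and in general up to a factor $(\log n)^{r/\Delta}$ \cite{Nen}.

\subsection{The Most General Theorem}\label{sub:general}

We will embed graphs by giving each vertex a binary string, whose length may depend on the vertex.

\begin{defn}
Fix an integer $h\ge1$. For $0\le k\le h$, a \textit{cell of level $k$} is a function $x:\{k+1,\ldots,h\}\to\{0,1\}$. We call $x(j)$ the \textit{bit} of $x$ in \textit{position} $j$.
\end{defn}

There are $2^{h-k}$ cells of level $k$. The cells form a binary tree whose root is the unique cell of level $h$.

\begin{thm}\label{thm:address}
For every integer $\Delta\ge1$ there is an integer $\gamma\ge1$ such that the following holds for all integers $h,t\ge1$. Let $G_1,\ldots,G_h$ be graphs of treewidth less than $t$ on a common vertex set $V$, let $A$ be a digraph on $V$ with out-degrees at most $\Delta$, and let $\ell_0:V\to\mathbb{Z}_{\ge0}$ satisfy $\sum_v 2^{\ell_0(v)}\le 2^h$. Then each $v\in V$ can be given a cell $x_v$, called its address, of some level $\ell(v)$ so that:
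\begin{itemize}
\item[(a)] If $uv\in E(G_k)$ and $k>\max\{\ell(u),\ell(v)\}$, then $x_u(k)=x_v(k)$.
\item[(b)] We have $\ell(v)\ge\ell_0(v)$ for all $v$, and $\ell(u)\ge\ell(v)-\gamma$ for every arc $v\to u$ of $A$.
\item[(c)] Each cell of level $k$ is the address of at most $3t(k+10)^4$ vertices.
\end{itemize}
\end{thm}

Each position is governed by its own graph, and this is what makes the theorem useful. For example, let $G$ be planar and $h=\lceil\log_2 n\rceil$. Following Baker \cite{Baker}, form $G_k$ by deleting the edges between breadth-first layers $i$ and $i+1$ for all $i\equiv k\pmod h$. Each $G_k$ has treewidth $O(h)$, and each edge of $G$ is missing from at most one $G_k$. By (a), adjacent vertices get addresses which differ in at most one common position. By (b) and (c), a vertex can then specify an out-neighbor using only $O(\log\log n)$ further bits.

Our proof of Theorem~\ref{thm:address} takes the idea of capping partial tuples from the vertex-balanced supersaturation of Longbrake and Spiro \cite{LS}, which builds on \cite{MS,McS}. They construct a family of tuples in which no partial tuple is used too often. To do so they prescribe a cap $D$ for every partial tuple, tune a weighted count $f$ so that the caps can be checked one entry at a time, and show by double counting that few partial tuples are saturated. Our tuples are the addresses, the partial tuples are their prefixes, and our $f$, which loosely resembles theirs, charges each vertex according to its level. Avoiding the saturated tuples costs a constant factor per entry, which we cannot afford over $\log n$ entries, so we instead enforce the caps by the rounding method of Beck and Fiala \cite{BF}. We do not need the dependent random choice or containers of \cite{LS}.

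The closest earlier argument for universal graphs is the proof of the general bound in \cite{ADJMNS}. It covers the graph by a bounded number of graphs with unicyclic components, removes a single set of separators, and distributes the remaining components by Beck--Fiala rounding. We take these ingredients from there. Storing separators at the nodes of a binary tree goes back to \cite{BCEGS,CG}. What we add is to balance at all $h$ scales, with a separate graph at each scale, and to choose the levels in advance so that the separators are themselves evenly distributed.

\textbf{Organization}. Section~\ref{sec:prelim} contains three standard tools. In Section~\ref{sec:balanced} we prove Theorem~\ref{thm:address} and construct suitable graphs $G_k$ for classes with small separators. We deduce Theorems~\ref{thm:separators} and \ref{thm:density} in Section~\ref{sec:universal}, and Section~\ref{sec:concluding} gives some open problems.

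\section{Preliminaries}\label{sec:prelim}

A \textit{tree-decomposition} of $G$ assigns a \textit{bag} of vertices to each node of a tree so that every edge of $G$ lies in some bag and the bags containing any given vertex form a non-empty subtree. The graph $G$ has \textit{treewidth} less than $t$ if this can be done with bags of size at most $t$. We start with the usual separator property.

\begin{lem}\label{lem:separator}
If $G$ has treewidth less than $t$ and its vertices have non-negative weights with sum $W$, then one can delete at most $t$ vertices so that every remaining component has weight at most $W/2$.
\end{lem}
\begin{proof}
Suppose that deleting any one bag leaves a component of weight more than $W/2$. Let each node of the tree point along the edge leading to the bags which meet this component. Some edge of the tree is then used in both directions. The two corresponding components are disjoint, which is impossible.
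\end{proof}

A \textit{depth-$\rho$ minor} of $G$ is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $\rho$. We use separators in Theorem~\ref{thm:separators} only through the following result of Dvo\v{r}\'ak and Norin.

\begin{thm}[\cite{DN}]\label{thm:DN}
If $\cG$ is a monotone class with strongly sublinear separators, then there exists $C_0$ such that for all $\rho\ge0$, every depth-$\rho$ minor of a graph in $\cG$ has average degree at most $C_0(\rho+1)^{C_0}$.
\end{thm}

Finally, we need a weighted form of the Beck--Fiala theorem, which also appears in \cite{ADJMNS}. We include its short proof.

\begin{lem}[\cite{BF}]\label{lem:BF}
Let $\cC,\cQ$ be finite sets, let $T>0$, and let $w:\cC\times\cQ\to\mathbb{R}_{\ge0}$ satisfy $\sum_Q w(C,Q)\le T$ for all $C\in\cC$. Then there exists $y\in\{0,1\}^{\cC}$ such that
\[\Big|\sum_{C\in\cC} w(C,Q)\big(y_C-\tfrac12\big)\Big|\le T\quad\text{for all }Q\in\cQ.\]
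\end{lem}
\begin{proof}
Start with $y_C=1/2$ for all $C$. Call $C$ \textit{undecided} if $0<y_C<1$, and call $Q$ \textit{saturated} if the sum of $w(C,Q)$ over the undecided $C$ exceeds $T$. If there are $u\ge1$ undecided elements, then they carry total weight at most $uT$, so fewer than $u$ elements of $\cQ$ are saturated. Hence there is a non-zero direction, supported on the undecided coordinates, along which $\sum_C w(C,Q)y_C$ is constant for every saturated $Q$. Move $y$ in this direction until another coordinate reaches $0$ or $1$, and repeat.

The sum in the statement equals $0$ up to the moment that $Q$ first fails to be saturated. After that it changes by at most $T$ in total.
\end{proof}

\section{Balanced Families}\label{sec:balanced}

Here we construct two balanced families. The first is a family of addresses in which no prefix carries too much weight. The second is a family of edge cuts in which few edges are used many times.

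\subsection{Balancing Vertices}

Throughout this subsection we fix the data of Theorem~\ref{thm:address} and set
\[\gamma=\lceil\log_{4/3}(2\Delta)\rceil,\qquad w_k=\frac{2^k}{(k+10)^4},\qquad T_k=\frac{9t\cdot 2^k}{(k+10)^2}.\]
Note that $w_{k+1}/w_k\ge 2(10/11)^4>4/3$ and $\sum_{k\ge1}(k+10)^{-2}\le 1/10$.

\begin{defn}
A function $\ell:V\to\{0,\ldots,h\}$ is \textit{admissible} if it satisfies Theorem~\ref{thm:address}(b). Given $\ell$, the \textit{weight} of $U\sub V$ is
\[f(U)=\sum_{v\in U}w_{\ell(v)}.\]
For $1\le k\le h$, a \textit{$k$-cluster} is the vertex set of a component of $G_k[\{v:\ell(v)<k\}]$.
\end{defn}

Condition (a) says exactly that the bit in position $k$ is constant on each $k$-cluster. We therefore want all of the clusters to be light, and we arrange this before choosing any bits.

\begin{lem}\label{lem:levels}
There is an admissible $\ell$ such that $f(V)\le 2^h$ and every $k$-cluster $C$ has $f(C)\le T_k$.
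\end{lem}
\begin{proof}
For $v\in V$ and $0\le k\le h$, to \textit{raise $v$ to $k$} is to replace each $\ell(u)$ by
\[\max\{\ell(u),\ k-\gamma\cdot\mathrm{dist}_A(v,u)\},\]
where $\mathrm{dist}_A$ denotes directed distance. This preserves the condition on arcs in (b). At most $\Delta^j$ vertices lie at distance $j$ from $v$, so raising increases $f(V)$ by at most
\begin{equation}\label{eq:raise}
\sum_{0\le j\le k/\gamma}\Delta^j w_{k-j\gamma}\le w_k\sum_{j\ge0}\big(\Delta(3/4)^\gamma\big)^j\le 2w_k.
\end{equation}

Write $z^+=\max\{z,0\}$ and define
\[\Psi(\ell)=f(V)+\sum_{k=1}^h\frac{\Psi_k(\ell)}{(k+10)^2},\qquad\text{where}\quad \Psi_k(\ell)=\sum_{k\text{-clusters }C}\big(f(C)-T_k/3\big)^+.\]
We always have $f(V)\le\Psi(\ell)\le 1.1f(V)$. Starting from $\ell\equiv0$ and raising each $v$ to $\ell_0(v)$ produces an admissible function with $f(V)\le 3\sum_v w_{\ell_0(v)}\le 2^{h-1}$. Thus an admissible $\ell$ which minimizes $\Psi$ has $f(V)\le 2^h$, and we fix such an $\ell$.

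Suppose that some $k$-cluster $C$ has $f(C)>T_k$. By Lemma~\ref{lem:separator}, there is a set $Z\sub C$ of size at most $t$ such that every component of $G_k[C\sm Z]$ has weight at most $f(C)/2$. Raise each vertex of $Z$ to $k$. The resulting function is admissible, and we estimate the change in $\Psi$ in two stages.

First pass to the new clusters while keeping the old weights. Each new $j$-cluster lies inside an old $j$-cluster, and $z\mapsto(z-T_j/3)^+$ is non-decreasing and superadditive on $[0,\infty)$. Hence no $\Psi_j$ increases. The set $C$ previously contributed $f(C)-T_k/3$ to $\Psi_k$. If at least two new $k$-clusters inside $C$ have weight more than $T_k/3$, then it now contributes at most $f(C)-2T_k/3$. Otherwise it contributes at most $f(C)/2-T_k/3$. In both cases $\Psi_k$ drops by at least $T_k/3$, so $\Psi$ drops by at least
\[\frac{T_k}{3(k+10)^2}=3tw_k.\]

Now pass to the new weights. By \eqref{eq:raise} the weights grow by at most $2tw_k$ in total. Each of $f(V),\Psi_1,\ldots,\Psi_h$ grows by at most this amount, so $\Psi$ grows by at most $2.2tw_k$. Altogether $\Psi$ has decreased, contradicting the choice of $\ell$.
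\end{proof}

With the levels fixed, we can choose the bits one position at a time.

\begin{proof}[Proof of Theorem~\ref{thm:address}]
Let $\ell$ be given by Lemma~\ref{lem:levels}, so that (b) holds. For $0\le k\le h$ define the cap
\[D(k)=2^k\Big(1+2\sum_{j=k+1}^h T_j2^{-j}\Big).\]
Then $D(h)=2^h$, $D(k-1)=D(k)/2+T_k$, and $D(k)\le 2^k(1+1.8t)\le 3t\cdot2^k$.

For a cell $Q$ of level $k$, let $V_Q$ be the set of $v$ with $\ell(v)\le k$ whose bits in positions $k+1,\ldots,h$ agree with $Q$. We choose the bits in the order $h,h-1,\ldots,1$ while maintaining
\begin{equation}\label{eq:cap}
f(V_Q)\le D(k)\quad\text{for every cell $Q$ of level $k$.}
\end{equation}
For $k=h$ this is the inequality $f(V)\le2^h$.

Suppose that $k\ge1$, that the bits in positions above $k$ have been chosen, and that \eqref{eq:cap} holds for $k$. Let $\cC$ be the set of $k$-clusters, let $\cQ$ be the set of cells of level $k$, and put $w(C,Q)=f(C\cap V_Q)$. The sets $V_Q$ are disjoint, so $\sum_Q w(C,Q)\le f(C)\le T_k$. Take $y$ from Lemma~\ref{lem:BF} with $T=T_k$, and set $x_v(k)=y_C$ for every $C\in\cC$ and $v\in C$. This gives (a) in position $k$. Each of the two cells $Q'$ of level $k-1$ which extend a cell $Q\in\cQ$ satisfies
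\[f(V_{Q'})\le\frac12\sum_{C}w(C,Q)+T_k\le\frac{D(k)}{2}+T_k=D(k-1),\]
so \eqref{eq:cap} holds for $k-1$.

Finally, a vertex whose address is a given cell $Q$ of level $k$ lies in $V_Q$ and has weight $w_k$. There are at most $D(k)/w_k\le3t(k+10)^4$ such vertices, which is (c).
\end{proof}

\subsection{Balancing Edges}

For a general class with small separators we need a substitute for Baker's layering. The next lemma finds one cheap cut. It is a weighted version of the argument of Plotkin, Rao, and Smith \cite{PRS}; closely related weighted separators were studied by Dvo\v{r}\'ak \cite{Dvo}.

\begin{lem}\label{lem:cut}
Let $G$ be an $n$-vertex graph, let $\kappa:E(G)\to\mathbb{R}_{>0}$, and let $0<\delta<1$. Put $L=\log_2(3n)$ and $\rho=2\lceil3L^2/\delta\rceil$. If $K_s$ is not a depth-$\rho$ minor of $G$, then there exists $X\sub E(G)$ with $\kappa(X)\le\delta\kappa(E(G))$ such that $G-X$ has treewidth less than $s^2\rho$.
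\end{lem}
\begin{proof}
We may assume that $G$ has an edge and rescale so that $\kappa(E(G))=n$. Let $\mu(v)=1+\sum_{e\ni v}\kappa(e)$, so that $\mu(V(G))=3n$, and let $\eta=\delta/(3L)$.

A \textit{frame} is a family $\cB$ of disjoint vertex sets, each of size at most $s\rho$ and inducing a connected graph of radius at most $\rho$, with an edge between every two of them. Write $V(\cB)$ for their union. By hypothesis a frame has fewer than $s$ members, so $|V(\cB)|\le s^2\rho$.

\begin{claim}
If $\cB$ is a frame and $U\sub V(G)\sm V(\cB)$, then there exists $X\sub E(G[U])$ with
\[\kappa(X)\le\eta\,\mu(U)\log_2\mu(U)\]
such that $G[U\cup V(\cB)]-X$ has a tree-decomposition with bags of size at most $s^2\rho$, one of which contains $V(\cB)$.
\end{claim}
\begin{proof}
We use induction on $|U|$. The case $U=\emptyset$ is trivial, with the convention $0\log_20=0$.

\textbf{Case 1:} Two vertices of $U$ are at distance more than $\rho$ in $G[U]$, possibly infinite. The balls of radius $R=\rho/2$ around them in $G[U]$ are disjoint, so one of them has $\mu$-measure at most $\mu(U)/2$. For $0\le j\le R$, let $S_j$ be the ball of radius $j$ with the same center as this one.

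The edges between $S_j$ and $U\sm S_j$ have total cost at most $\mu(S_{j+1})-\mu(S_j)$. If this cost exceeded $\eta\mu(S_j)$ for all $j<R$, then we would have $\mu(S_R)>(1+\eta)^R\ge2^{\eta R}\ge3n$, which is impossible. So for some $S=S_j$ the cost is at most $\eta\mu(S)$.

Delete the edges between $S$ and $U\sm S$, apply induction to each of these sets with the frame $\cB$, and join the two bags containing $V(\cB)$. Since $\mu(S)\le\mu(U)/2$, the total cost is at most
\[\eta\mu(S)\big(1+\log_2\mu(S)\big)+\eta\mu(U\sm S)\log_2\mu(U\sm S)\le\eta\mu(U)\log_2\mu(U).\]

\textbf{Case 2:} $G[U]$ has diameter at most $\rho$. Let $\cB'$ consist of the members of $\cB$ which have a neighbor in $U$, and fix $v\in U$. For each member of $\cB'$, take a shortest path in $G[U]$ from $v$ to one of its neighbors. Let $B$ consist of $v$ and the vertices of these paths. Then $|B|\le1+(s-1)\rho\le s\rho$, and $\cB'\cup\{B\}$ is a frame.

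Apply induction to $U\sm B$ with this frame. Attach a new bag $V(\cB)$ to a bag which contains $V(\cB')\cup B$. This gives the required decomposition because no vertex of $V(\cB)\sm V(\cB')$ has a neighbor in $U$.
\end{proof}

The claim with $\cB=\emptyset$ and $U=V(G)$ gives $\kappa(X)\le3\eta nL=\delta n$, as desired.
\end{proof}

We now add cuts to a family one at a time, making an edge more expensive whenever it is used.

\begin{cor}\label{cor:cuts}
If $\cG$ is a monotone class with strongly sublinear separators, then there is an integer $C_1$ such that the following holds. Let $G\in\cG$ have $n$ vertices, let $h\ge\log_2(3n)$ and $\Lambda\ge2$ be integers, and let $\kappa_0:E(G)\to\mathbb{R}_{>0}$. Then there are $X_1,\ldots,X_h\sub E(G)$ such that each $G-X_k$ has treewidth less than $(h\Lambda)^{C_1}$ and
\[\sum_{e\in E(G)}\kappa_0(e)\Lambda^{m(e)}\le3\kappa_0(E(G)),\qquad\text{where } m(e)=|\{k:e\in X_k\}|.\]
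\end{cor}
\begin{proof}
Given $\kappa_{k-1}$, obtain $X_k$ from Lemma~\ref{lem:cut} with these costs and $\delta=1/(h\Lambda)$. Obtain $\kappa_k$ by multiplying the costs of the edges in $X_k$ by $\Lambda$. Here $\rho\le6h^3\Lambda$, so Theorem~\ref{thm:DN} lets us take $s$ bounded by a polynomial in $h\Lambda$. This gives the treewidth bound. Each step multiplies the total cost by at most $1+\delta\Lambda=1+1/h$, so $\kappa_h(E(G))\le3\kappa_0(E(G))$.
\end{proof}

\section{Universality Results}\label{sec:universal}

Both host graphs are built from the following objects.

\begin{defn}
Given $h$ and $t$, a \textit{name of level $k$} is a pair $(x,\tau)$, where $x$ is a cell of level $k$ and $\tau$ is an integer with $1\le\tau\le3t(k+10)^4$. The bits of the name are the bits of $x$.
\end{defn}

By Theorem~\ref{thm:address}(c), the addresses $x_v$ can always be extended to pairwise distinct names $N(v)=(x_v,\tau_v)$.

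\subsection{Proof of Theorem~\ref{thm:separators}}

\begin{proof}
We must find a single sparse graph in which every $n$-vertex member of $\cG$ is an induced subgraph. By Theorem~\ref{thm:DN} with $\rho=0$, the graphs in $\cG$ have bounded degeneracy. So there is an integer $\Delta\ge1$ such that each of them has an orientation with out-degrees at most $\Delta$. Take $\gamma$ from Theorem~\ref{thm:address} and $C_1$ from Corollary~\ref{cor:cuts}, and set
\[h=\lceil\log_2(16\Delta^2n)\rceil,\qquad\Lambda=(h+1)^{2\Delta},\qquad t=(h\Lambda)^{C_1}.\]

Let $N$ and $N'$ be names of levels $k$ and $k'$. We say that $N'$ is \textit{$j$-close} to $N$ if $k'\ge k-\gamma$ and their bits differ in at most $j$ of the positions where both are defined. A \textit{label of level $k$} is a triple $(N,j,S)$ in which
\begin{itemize}
\item $N$ is a name of level $k$,
\item $j\ge0$ is an integer with $\Lambda^j\le2^k$, and
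\item $S$ is a set of at most $\Delta$ names, each of which is $j$-close to $N$.
\end{itemize}
A label $(N,j,S)$ of level $k$ \textit{points to} a label $(N',j',S')$ if $N'\in S$ and $\Lambda^{j'}\le2^k$. Let $\Gamma$ be the graph on all labels in which two distinct labels are adjacent if one points to the other.

\begin{claim}
The graph $\Gamma$ has $n(\log n)^{O(1)}$ vertices and edges.
\end{claim}
\begin{proof}
Let $P=(h+1)\cdot2^\gamma\cdot3t(h+10)^4$. A name which is $j$-close to $N$ is determined by its level, the positions where it differs from $N$, its at most $\gamma$ bits in positions where $N$ is undefined, and its entry $\tau$. So there are at most $P(h+1)^j$ such names. Given $N$ and $j$, the number of choices for $S$ is then at most
\[\big(2P(h+1)^j\big)^\Delta=(2P)^\Delta\Lambda^{j/2}.\]
Put $M=(h+1)(2P)^\Delta$. It follows that for any name $N$ and any $k\le h$, at most $M2^{k/2}$ labels $(N,j,S)$ have $\Lambda^j\le2^k$.

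There are at most $P2^{h-k}$ names of level $k$, and hence at most $PM2^{h-k/2}$ labels of level $k$. Each of them points to at most $\Delta M2^{k/2}$ labels. Summing over $k$ shows that $v(\Gamma)$ and $e(\Gamma)$ are at most $(h+1)\Delta PM^22^h$. The claim follows because $2^h=O(n)$ and $P,M=h^{O(1)}$.
\end{proof}

Now let $G\in\cG$ have $n$ vertices, and let $A$ be an orientation of $G$ with out-degrees at most $\Delta$. Let $b(u)$ be one more than the in-degree of $u$, so that $\sum_ub(u)\le2\Delta n$. Give every arc leaving $u$ the cost $\kappa_0=b(u)$, so that $\kappa_0(E(G))\le2\Delta^2n$.

Take $X_1,\ldots,X_h$ and $m$ from Corollary~\ref{cor:cuts}. Let $j(u)$ be the maximum of $m(e)$ over the arcs $e$ leaving $u$, with $j(u)=0$ if there are none. Let $\ell_0(v)$ be the least integer such that $2^{\ell_0(v)}\ge\Lambda^{j(u)}$ whenever $u=v$ or $v\to u$. Each $u$ is considered in this way for exactly $b(u)$ vertices $v$, so
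\[\sum_v2^{\ell_0(v)}\le2\sum_ub(u)\Lambda^{j(u)}\le2\sum_ub(u)+2\sum_e\kappa_0(e)\Lambda^{m(e)}\le4\Delta n+12\Delta^2n\le2^h.\]
We may therefore apply Theorem~\ref{thm:address} with $G_k=G-X_k$. Extend the addresses to distinct names $N(v)$, and define
\[\varphi(v)=\big(N(v),\ j(v),\ \{N(u):v\to u\}\big).\]

Consider an arc $e$ from $v$ to $u$. By (a), the addresses $x_u$ and $x_v$ can differ in a common position $k$ only if $e\in X_k$, which happens for at most $j(v)$ values of $k$. By (b) we have $\ell(u)\ge\ell(v)-\gamma$. Thus $N(u)$ is $j(v)$-close to $N(v)$. Since also $\Lambda^{j(v)}\le2^{\ell_0(v)}\le2^{\ell(v)}$, each $\varphi(v)$ is a label. The map $\varphi$ is injective because the names are distinct.

If $v\to u$, then $\Lambda^{j(u)}\le2^{\ell_0(v)}\le2^{\ell(v)}$, so $\varphi(v)$ points to $\varphi(u)$. Conversely, if $\varphi(v)$ points to $\varphi(u)$, then $N(u)$ is the name of an out-neighbor of $v$, and that out-neighbor must be $u$. Hence $\varphi$ embeds $G$ as an induced subgraph of $\Gamma$.
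\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}

Write $d=a/b$ with positive integers $a,b$ and $a\ge2$, so that $b<(r-1)a$. We first split the edges among $a$ colors. Decompositions of this kind were obtained from matroid partitioning in \cite{ADJMNS,Nen}.

\begin{defn}
A \textit{pattern} on an $r$-set $e$ consists of sets $O_1,\ldots,O_a\sub e$ and elements $z_i\in e\sm O_i$ such that $\sum_i|O_i|=b$ and $z_1,\ldots,z_a$ are not all equal.
\end{defn}

\begin{lem}\label{lem:patterns}
If $H$ is an $r$-graph of density at most $a/b$, then each edge $e$ can be given a pattern $(O_i(e),z_i(e))_{i\le a}$ so that for every $i$ the sets $O_i(e)$ are pairwise disjoint.
\end{lem}
\begin{proof}
Give each edge $b$ tokens. Any $q$ edges cover at least $qb/a$ vertices. By Hall's theorem, each token can therefore be sent to a vertex of its edge so that no vertex receives more than $a$ tokens.

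Split the tokens of each edge into $r-1$ groups of size at most $a$. The tokens are now the edges of a bipartite multigraph between groups and vertices with maximum degree at most $a$. By K\H{o}nig's theorem, this multigraph has a proper edge-coloring with $a$ colors. Let $O_i(e)$ be the set of vertices which receive a token of color $i$ from $e$. No vertex receives two tokens of one color, so these sets are disjoint for fixed $i$ and $\sum_i|O_i(e)|=b$. Each group uses a color at most once, so $|O_i(e)|\le r-1$.

Because $b<(r-1)a$, some color $i_0$ has $|O_{i_0}(e)|\le r-2$. Choose $z_i(e)\in e\sm O_i(e)$ arbitrarily for $i\ne i_0$. There are at least two options for $z_{i_0}(e)$, and one of them makes the $z_i(e)$ not all equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $h=\lceil\log_2n\rceil$, $t=3$, and $\Delta=a(r-1)$, and take $\gamma$ from Theorem~\ref{thm:address}. Implicit constants may depend on $r,a,b$.

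The vertices of our host $\Gamma$ are the names, of which there are $\sum_k9(k+10)^42^{h-k}=O(n)$. An $r$-set of names whose lowest level is $k$ is an edge of $\Gamma$ if it has a pattern such that for every $i$:
\begin{itemize}
\item[(i)] Every member of $O_i$ has level at most $k+\gamma$.
\item[(ii)] For each position $j>k+\gamma$ with $j\equiv i\pmod a$, all members of $O_i\cup\{z_i\}$ of level less than $j$ have the same bit in position $j$.
\end{itemize}

\begin{claim}
We have $e(\Gamma)=O(n^{r-1/d})$.
\end{claim}
\begin{proof}
Fix the levels $k_1,\ldots,k_r$ of an ordered edge, and fix one of the $O(1)$ patterns on $\{1,\ldots,r\}$ which satisfy (i). Let $k=\min_sk_s$ and $\sigma=\sum_s(k_s-k)$. Choose cells of these levels independently and uniformly at random.

In a position $j>k+\gamma$ with $j\equiv i\pmod a$, condition (ii) holds with probability $2^{-|O_i|}$ if $j>k_{z_i}$, and with probability at most $2^{1-|O_i|}$ otherwise. Different positions are independent. For each $i$ there are at least $(h-k)/a-O(1)$ such positions, and at most $(k_{z_i}-k)/a+1$ of them have $j\le k_{z_i}$. No index equals $z_i$ for all $a$ values of $i$, so $\sum_i(k_{z_i}-k)\le(a-1)\sigma$. Hence (ii) holds everywhere with probability
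\[O\big(2^{-(h-k)/d+(1-1/a)\sigma}\big).\]

There are $2^{r(h-k)-\sigma}$ choices for the cells. The number of ordered edges with these levels is therefore
\[O\Big(2^{(r-1/d)h}\cdot2^{-(r-1/d)k-\sigma/a}\prod_{s=1}^r(k_s+10)^4\Big).\]
Since $r-1/d>1$ and $\sum_sk_s=rk+\sigma$, we have $(r-1/d)k+\sigma/a\ge\frac1{ra}\sum_sk_s$. Summing over all levels gives
\[e(\Gamma)=O\bigg(2^{(r-1/d)h}\Big(\sum_{j\ge0}(j+10)^42^{-j/(ra)}\Big)^r\bigg)=O(n^{r-1/d}).\qedhere\]
\end{proof}

Now let $H$ be an $n$-vertex $r$-graph of density at most $d$, with patterns as in Lemma~\ref{lem:patterns}. For each $i$ and each edge $e$, take a directed path which visits the vertices of $O_i(e)$ in any order and then ends at $z_i(e)$. Let $F_i$ be the union of these paths over all $e$. The sets $O_i(e)$ are disjoint, so every vertex has out-degree at most one in $F_i$. Each component of the underlying graph thus has at most one cycle, and so this graph has treewidth less than $3$.

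For $k\equiv i\pmod a$, let $G_k$ be the underlying graph of $F_i$. Let $A$ have an arc from $v$ to every other vertex of $e$ whenever $v\in O_i(e)$ for some $i$. Its out-degrees are at most $a(r-1)=\Delta$. Apply Theorem~\ref{thm:address} with $\ell_0\equiv0$, and extend the addresses to distinct names.

Consider an edge $e$ of $H$ whose lowest level is $k$. Each vertex of $O_i(e)$ either has level $k$ or sends an arc to a vertex of level $k$, so (b) gives (i). If $j>k+\gamma$ and $j\equiv i\pmod a$, then every vertex of $O_i(e)$ has level less than $j$. Applying (a) along the path through $O_i(e)$ to $z_i(e)$ gives (ii). The names of the vertices of $e$ thus form an edge of $\Gamma$, and so $H\sub\Gamma$.
\end{proof}

\section{Concluding Remarks}\label{sec:concluding}

Theorem~\ref{thm:density} gives the correct order of magnitude for graphs of density $d>1$, and it cannot extend to $d=1$ because trees require $\Omega(n\log n)$ edges. Theorem~\ref{thm:separators} is tight only up to the power of the logarithm, which we have not tried to optimize. In particular, we do not settle the following.

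\begin{quest}
Do the $n$-vertex planar graphs have a universal graph with $O(n\log n)$ edges? Do they have an induced-universal graph with $O(n)$ vertices?
\end{quest}

Our argument loses logarithmic factors in several places. The graphs $G_k$ have treewidth growing with $n$, the caps leave room for a rounding error at every level, and a label must record the level of each out-neighbor and the positions where their addresses differ. The rounding loss is harmless in Theorem~\ref{thm:density} because the edge counts there decay geometrically with the level. For planar graphs every level contributes comparably, so a new idea seems to be needed.

\end{document}
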